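\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Infinite-time singularity type of the K\"ahler-Ricci flow]{Infinite-time singularity type of the K\"ahler-Ricci flow: the general K\"ahler case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A long time solution of the K\"ahler-Ricci flow on a compact K\"ahler manifold is of type III if and only if a finite \'etale cover of the manifold is a smooth family of complex tori over a canonically polarized manifold. Neither projectivity nor semi-ampleness of the canonical line bundle is assumed. When the canonical line bundle is semi-ample, we also show that in all other cases the curvature grows at least at the rate $e^t$, which is sharp.
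\end{abstract}

\maketitle

\section{Introduction}
This paper determines which compact K\"ahler manifolds carry a long time solution of the K\"ahler-Ricci flow with bounded curvature.

Let $X$ be a compact connected K\"ahler manifold of dimension $n$. The solution of the normalized flow
\begin{equation}\label{nkrf}
\partial_t\omega=-Ric(\omega)-\omega,\qquad \omega(0)=\omega_0,
\end{equation}
exists for all time exactly when $K_X$ is nef \cite{C,TZo}, and we assume this throughout. Following \cite{Ha}, the solution is of \emph{type III} if $|Rm(\omega(t))|_{\omega(t)}$ is bounded on $X\times[0,\infty)$, and of \emph{type IIb} otherwise. The type does not depend on $\omega_0$, by \cite{Z1} when $K_X$ is semi-ample and by \cite{WZ} in general. One therefore wants to read it off from the complex structure of $X$; see \cite[Problem 1.1]{Z2}.

Most earlier work assumes that $K_X$ is semi-ample. In that case the pluricanonical system gives a map with connected fibers
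$$f:X\to X_{can}$$
onto a normal projective variety of dimension $kod(X)$. Tosatti and Y.G. Zhang \cite{ToZ}, building on \cite{FZ,HT}, determined the type for surfaces, and in all dimensions outside the following case:
\begin{itemize}
\item[($\star$)] \emph{$0<kod(X)<n$, the general fiber of $f$ is a finite \'etale quotient of a torus, and $f$ is not a submersion onto a manifold.}
\end{itemize}
In case ($\star$) with $kod(X)=1$, Y.S. Zhang \cite[Theorem 1.3]{Z2} found a necessary condition for type III: each singular fiber has characteristic index $(\frac1l,1)$ for some integer $l\ge1$. (The index is the pair formed by the log-canonical threshold and the log-canonical multiplicity.) Very recently he characterized type III by the existence of a finite \'etale cover with a smooth torus fibration \cite{Z3}, in three situations: $X$ is projective with semi-ample $K_X$; the numerical dimension of $K_X$ is one; or $n=3$. His proofs use the structure theorems of H\"oring \cite{Ho} and Iwai--Matsumura \cite{IM}, and he points out that the K\"ahler analogue of the former is unclear.

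Our main result removes all of these restrictions. We write $H$ for the holomorphic sectional curvature, and we count a point both as a torus and as a manifold with ample canonical bundle.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold with $K_X$ nef. The following are equivalent.
\begin{itemize}
\item[(1)] Every solution of \eqref{nkrf} on $X$ is of type III.
\item[(2)] Some solution satisfies $\liminf_{t\to\infty}\sup_XH(\omega(t))<\infty$.
\item[(3)] A finite \'etale cover of $X$ admits a holomorphic submersion, whose fibers are complex tori, onto a projective manifold with ample canonical bundle.
\end{itemize}
If these conditions hold, then $K_X$ is semi-ample.
\end{thm}

Semi-ampleness is thus a conclusion, and no case of the Abundance Conjecture is used. (A proof of that conjecture for projective varieties has been announced in \cite{OA}; see \cite{HL} for recent work in the K\"ahler setting.) The equivalence of (1) and (3) is new for non-projective $X$ in case ($\star$) with $n\ge4$ and $kod(X)\ge2$ even if abundance is granted.

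The second result locates the blowup and bounds its speed from below, a question raised in \cite[Section 2]{Z2}. Let $h$ be a proper surjective holomorphic map with connected fibers from a complex manifold onto a normal space. We say that $h$ is \emph{Seifert at} a point $y$ if $y$ has a neighborhood $U$ such that $h^{-1}(U)$ has a finite \'etale Galois cover $W$ with the following property: there is a proper holomorphic submersion from $W$ onto a ball, whose fibers are complex tori and are the connected components of the fibers of $W\to U$.

\begin{thm}\label{rate}
Let $X$ be a compact K\"ahler manifold with $K_X$ semi-ample. If $f$ is not Seifert at $y\in X_{can}$, then for every neighborhood $N$ of $f^{-1}(y)$ and every solution of \eqref{nkrf},
$$\liminf_{t\to\infty}\Big(e^{-t}\sup_NH(\omega(t))\Big)>0.$$
If $f$ is Seifert at every point, then every solution is of type III.
\end{thm}

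So in the semi-ample case the curvature is either bounded or at least $ce^t$ for all large $t$. The rate $e^t$ was known to occur along rational curves in the fibers and along smooth fibers which are not torus quotients \cite{ToZ,FZy}. In Kodaira dimension one we obtain the following sharpening of \cite[Theorems 1.3 and 2.1]{Z2}.

\begin{cor}\label{cor}
Let $K_X$ be semi-ample with $kod(X)=1$. Suppose that, along some sequence of times tending to infinity, the sectional curvature of $\omega(t)$ is at most $o(e^t)$ on a fixed neighborhood of a fiber $X_s$. Then $X_s=lF$, where $l\ge1$ and $F$ is a smooth finite \'etale quotient of a torus. In particular the characteristic index of $X_s$ is $(\frac1l,1)$.
\end{cor}

The proof has two parts. The first is a local structure theorem for fibrations, which takes the place of H\"oring's theorem. The second constructs the fibration when $K_X$ is only nef. As in \cite{Z2}, we study the collapsed limit of the flow. We show that this limit is an orbifold whose real dimension is twice the numerical dimension of $K_X$, using a quantitative form of a theorem of Loray--Pereira--Touzet \cite{LPT} and a compactness argument of Ruan \cite{Ru}. The fibers of the collapse then give rise to compact analytic subvarieties.

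\section{Proofs}\label{pf}
Put $\alpha=2\pi c_1(K_X)$. Let $\nu$ be the largest integer with $\alpha^\nu\ne0$, and let $m=n-\nu$. If $K_X$ is semi-ample, then $\nu=\dim X_{can}$. For a sequence $t_i\to\infty$ we write $\omega_i=\omega(t_i)$ and $\ve_i=e^{-t_i}$. Positive constants $c,C$ are independent of $i$, and we pass to subsequences freely. We have
\begin{equation}\label{class}
[\omega_i]=(1-\ve_i)\alpha+\ve_i[\omega_0],\qquad c\,\ve_i^m\le\int_X\omega_i^n\le C\ve_i^m .
\end{equation}
The scalar curvature $R$ is uniformly bounded below along the flow. It follows that at every point, for $\kappa\ge1$,
\begin{equation}\label{hsc}
H\le\kappa\quad\Longrightarrow\quad|Rm|\le C\kappa .
\end{equation}
Indeed, $\kappa-H$ is a nonnegative polynomial of degree four on the unit sphere with mean at most $C\kappa$. It is therefore bounded by $C\kappa$, and $H$ determines $Rm$.

\subsection{Local structure of the fibration}

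\begin{prop}\label{local}
Let $\Omega\subset X$ be open, and let $h:\Omega\to U$ be a proper surjective holomorphic map with connected fibers onto a connected normal space of dimension $\nu$. Suppose that $\alpha|_\Omega=0$ in $H^2(\Omega,\R)$, and that $\kappa_i=\sup_\Omega|Rm(\omega_i)|_{\omega_i}$ satisfies $\ve_i\kappa_i\to0$. Then $h$ is Seifert at every point.
\end{prop}

\begin{proof}
The statement is local on $U$, so we may assume that $U$ is embedded in some $\C^N$. Let $U^\circ$ be the set of smooth points of $U$ which are regular values of $h$.

\emph{Step 1. Let $A$ be a connected reduced compact complex space, $a:A\to\Omega$ a finite holomorphic map, and $E$ a holomorphic tensor bundle of $X$. A holomorphic section $s$ of $a^*E$ which has a zero vanishes identically.}

This is a form of the numerical flatness observed in \cite[Proposition 2.1]{Z3}; compare \cite{DPS}. If the claim fails, then on some irreducible component $s$ has a zero but does not vanish identically. Replace $A$ by a K\"ahler resolution of this component. Then
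$$C\kappa_i\,a^*\omega_i+\ddb\log|s|^2_{\omega_i}$$
is a closed positive current, with a positive Lelong number independent of $i$ at the zero. Its class is $C\kappa_i\ve_i[a^*\omega_0]$, so its mass tends to zero. This is a contradiction.

\emph{Step 2. All fibers have pure dimension $m$.}

Let $A$ be an irreducible component of a fiber, $q$ its codimension and $x$ a smooth point of $A$. We must show that $q\ge\nu$.

Let $u\not\equiv0$ be holomorphic near $A$, and let $k$ be its least vanishing order at a point of $A$. The $k$-th derivatives of $u$ define a nonzero section of $S^kT_X^*|_A$, which has no zero by Step 1. Thus $u$ has order $k$ at every point of $A$. Its leading form at $x$ therefore lies in the $k$-th symmetric power of the conormal space of $A$, which has dimension $q$.

Choose functions $\phi=(\phi_1,\dots,\phi_\nu)$ pulled back from a neighborhood of $h(A)$, and coordinates $z$ at $x$, such that $\det(\partial\phi_j/\partial z_l)_{j,l\le\nu}$ has finite order $e$ at $x$. For a polynomial $P$ in $\nu$ variables, Cramer's rule gives
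$$\operatorname{ord}_x(\partial_jP)(\phi)\ge\operatorname{ord}_xP(\phi)-e-1 .$$
Differentiating $P\ne0$ until it becomes a nonzero constant, we get $\operatorname{ord}_xP(\phi)\le(e+1)\deg P$. Now filter the polynomials of degree at most $d$ by the order of $P(\phi)$ at $x$. The previous paragraph gives
$$\binom{d+\nu}{\nu}\le\sum_{k\le(e+1)d}\dim S^k\C^q=O(d^q),$$
so $q\ge\nu$. If $m=0$, then $h$ is an isomorphism and we are done. Assume from now on that $m\ge1$.

\emph{Step 3. Limits of smooth fibers are immersed tori.}

A fiber $F$ over $U^\circ$ has trivial normal bundle, so $c_j(F)=c_j(X)|_F$. Hence $c_1(F)=0$ in real cohomology. If $m\ge2$, then computing $c_2(X)$ with $\omega_i$ gives
$$\ve_i^{m-2}\big|c_2(F)\cdot[\omega_0]^{m-2}\big|\le C\kappa_i^2\int_F\omega_i^m\le C\kappa_i^2\ve_i^m ,$$
so $c_2(F)\cdot[\omega_0]^{m-2}=0$. By Yau's theorem \cite{Y}, $F$ has a flat K\"ahler metric. The translations in the Bieberbach group $\pi_1(F)$ form a characteristic subgroup, which defines a canonical finite cover of $F$ by a torus.

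Let $\gamma:\Delta\to\Omega$ be a holomorphic disc with $h(\gamma(\Delta\setminus\{0\}))\subset U^\circ$. We claim that there are $s_k\to0$, $s_k\neq0$, and holomorphic coverings $a_k$ from $\C^m$ onto the fiber through $\gamma(s_k)$, with $a_k(0)=\gamma(s_k)$, which converge locally uniformly to an \emph{immersion} $a:\C^m\to\Omega$ that is periodic under a lattice of rank $2m$.

Pull the family of fibers back to $\Delta\setminus\{0\}$. It has the section $\gamma$, so the canonical torus covers fit together into a finite \'etale cover of the total space. By the Grauert--Remmert extension theorem, this cover extends to a normal space $\mathcal A$ which is finite over the closure of the family in $\Omega\times\Delta$. Let $p:\mathcal A\to\Omega$ and $g:\mathcal A\to\Delta$ be the projections. The central fiber $A_0$ of $g$ is connected. After a base change $s\mapsto s^l$ and normalization, $g$ vanishes to order one along each component of $A_0$.

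Let $\mathcal K$ be the kernel of $p^*dh:p^*T_X\to\mathcal O^N_{\mathcal A}$. Away from $A_0$ it is the relative tangent bundle of a family of tori. Hence the torsion-free coherent sheaf $g_*\mathcal K$ is free of rank $m$ near $0$; let $\xi_1,\dots,\xi_m$ be a basis. For $0\ne w\in\C^m$, the section $\xi=\sum w_j\xi_j$ of $p^*T_X$ does not vanish identically on $A_0$. Otherwise $\xi/g$ would be holomorphic by normality, and would be a section of $\mathcal K$, which is impossible for a basis. By Step 1, $\xi$ has no zero on $A_0$. So $c|w|\le|\sum w_j\xi_j|_{\omega_0}\le C|w|$ near $A_0$.

For small $s\ne0$, the flows of the $\xi_j$ identify $g^{-1}(s)$ with $\C^m/\Lambda_s$. They give a covering $a_s$ of the fiber through $\gamma(s)$ such that
$$a_s(0)=\gamma(s),\qquad c\,\omega_{\C^m}\le a_s^*\omega_0\le C\omega_{\C^m}.$$
A subsequence converges to an immersion $a$. Along it, the maps $a_s$ are injective on a fixed ball, so the lattices $\Lambda_s$ have no short vectors. Their covolumes are bounded, because $\int_{g^{-1}(s)}p^*\omega_0^m$ is constant. By Mahler's compactness theorem they subconverge to a lattice, under which $a$ is periodic. This proves the claim.

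\emph{Step 4. Conclusion.}

Over $U^\circ$, the kernel of $dh$ is a section of the Grassmann bundle of $m$-planes in $T_X$. The closure $\hat\Omega$ of this section is an irreducible analytic set, proper and bimeromorphic over $\Omega$. Every point of $\hat\Omega$ is the center of a disc whose other points lie over $U^\circ$. By Steps 2 and 3, a point of $\hat\Omega$ over $x$ is therefore the tangent plane of a smooth irreducible component of the germ of $h^{-1}(h(x))$ at $x$. There are finitely many such components. Thus $\hat\Omega\to\Omega$ is finite, hence an isomorphism, and $\ker dh$ extends to a nonsingular holomorphic foliation $\mathcal F$ of $\Omega$.

The immersions $a$ of Step 3 are tangent to $\mathcal F$. So each leaf is a finite \'etale quotient of a torus and is an irreducible component of a fiber. Since leaves are disjoint and fibers are connected, the leaves are the reduced fibers.

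The restriction of $h$ to a germ of transversal is finite, and it is preserved by the holonomy. Hence each leaf $F$ has finite holonomy. By Reeb stability, $F$ has a saturated neighborhood which retracts onto $F$, and whose holonomy cover is a proper holomorphic submersion onto a ball. Take for $W$ the cover defined by the translations in $\pi_1(F)$ that have trivial holonomy. The fibers of $W$ over the ball are flat K\"ahler manifolds with abelian fundamental group, so they are tori.
\end{proof}

\subsection{Passing to a finite cover}
For algebraic fibrations, results like the next lemma go back to Koll\'ar \cite{Ko}.

\begin{lem}\label{cover}
Suppose that $h:X\to Y$ is Seifert at every point, with fibers of dimension $m$. Then there are a finite \'etale cover $X'\to X$ and a holomorphic submersion $h':X'\to Y'$ onto a compact manifold, whose fibers are complex tori and are the connected components of the fibers of $X'\to Y$.
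\end{lem}

\begin{proof}
The reduced fibers of $h$ are the leaves of a foliation $\mathcal F$, and they are compact flat manifolds. On a general leaf, the translations in its Bieberbach group define a lattice $\mathbb L_x\subset T_x\mathcal F$ at each point $x$.

On a local cover $W$, the group $\Lambda=H_1(W,\Z)$ is a lattice of vector fields along the fibers, and the real torus $\Lambda_\R/\Lambda$ acts on $W$ by biholomorphisms. On the connected dense open subset of $W$ formed by the general leaves, $\mathbb L$ is a locally constant subgroup of $\Lambda\otimes\mathbb Q$, so it is constant. Therefore $\mathbb L$ extends to a local system on $X$ with $\mathbb L\otimes\R=T\mathcal F$. For $\lambda\in\mathbb L_x$, the leafwise geodesic $c_\lambda:[0,1]\to X$ with initial velocity $\lambda$ is closed. This holds on general leaves by definition, and on all leaves by continuity.

Average $\omega_0$ over the local torus actions. The averages agree on overlaps, and give a K\"ahler form $\bar\omega$ invariant under the local sections $\xi,\xi'$ of $\mathbb L$. As these commute, $\iota_\xi\bar\omega$ is closed and $\bar\omega(\xi,\xi')$ is constant. Hence the $\bar\omega$-orthogonal projection $TX\to T\mathcal F$ is a closed $1$-form with values in $\mathbb L\otimes\R$. Integrating it on the universal cover of $X$ gives a map to $\R^{2m}$, equivariant under a representation
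$$\rho:\pi_1(X)\to\R^{2m}\rtimes GL_{2m}(\Z).$$
On each leaf $F$ this map is the developing map of the flat structure. So $\rho$ embeds $\pi_1(F)$ as a Bieberbach group. The loops $c_\lambda$ represent the subgroup $\Z^{2m}$, which has finite index in it.

Let $\bar\rho$ be the induced representation in $(\R/\Z)^{2m}\rtimes GL_{2m}(\Z)$. Since $\pi_1(X)$ is finitely generated, $\bar\rho$ takes values in $G^{2m}\rtimes GL_{2m}(\Z)$ for a finitely generated subgroup $G\subset\R/\Z$. Choose a torsion-free subgroup $G_1\subset G$ of finite index, and let $\Gamma(3)\subset GL_{2m}(\Z)$ be the congruence subgroup of level $3$. Then $G_1^{2m}\rtimes\Gamma(3)$ is torsion-free and of finite index. Let $X'$ be the cover defined by its preimage under $\bar\rho$.

The groups $\bar\rho(\pi_1(F))$ are finite. Hence the fundamental group of each leaf in $X'$ consists exactly of the classes of the loops $c_\lambda$, and the leaf is a torus. These loops close up in $X'$ at every base point and vary continuously with it, so their holonomy is trivial. By Reeb stability the leaf space $Y'$ is a complex manifold and $X'\to Y'$ is a holomorphic submersion.
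\end{proof}

\begin{lem}\label{ample}
Let $h':X'\to Y'$ be a holomorphic submersion of compact K\"ahler manifolds whose fibers are complex tori. Then $K_{X'}=h'^*L$ for a line bundle $L$, and $L$ is ample if and only if $K_{Y'}$ is ample.
\end{lem}

\begin{proof}
We have $L=K_{Y'}\otimes\Lambda_H$, where $\Lambda_H=h'_*K_{X'/Y'}$ is the Hodge line bundle. A K\"ahler class of $X'$ gives a real polarization of the fibers, and hence a period map $\tau$ from the universal cover of $Y'$ to the Siegel upper half space. The $L^2$ metric on $\Lambda_H$ has curvature $\omega_{WP}=-\ddb\log\det\operatorname{Im}\tau\ge0$. So $L$ is ample if $K_{Y'}$ is.

For the converse we argue in the manner of \cite{WY}. Suppose that $c_1(K_{Y'})+s\,c_1(\Lambda_H)$ is a K\"ahler class for some $s\in[0,1]$. By the Aubin--Yau theorem there is a K\"ahler metric $\eta$ with $Ric(\eta)=-\eta+s\,\omega_{WP}\ge-\eta$. The Siegel metric has holomorphic sectional curvature bounded above by a negative constant. The Schwarz lemma of Yau and Royden \cite{Ro} therefore gives $\omega_{WP}\le C\eta$, with $C$ independent of $s$. Thus the class remains K\"ahler when $s$ is decreased by at most $1/(2C)$. Starting from $s=1$, we reach $s=0$ in finitely many steps.
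\end{proof}

\begin{proof}[Proof of (3)$\Rightarrow$(1) in Theorem \ref{main}]
Let $h':X'\to Y'$ be as in (3). By Lemma \ref{ample}, $K_{X'}$ is semi-ample and $h'$ is its semi-ample fibration. By \cite[Theorem 1.5]{ToZ}, every solution is of type III when the canonical bundle is ample, when the manifold is a torus, and when the semi-ample fibration is a submersion with torus fibers. A solution on $X$ pulls back to one on $X'$, so (1) holds. Semi-ampleness descends under finite \'etale covers by taking norms of sections, so $K_X$ is semi-ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate} and Corollary \ref{cor}]
Choose a connected neighborhood $U$ of $y$ such that $\Omega=f^{-1}(U)$ lies in $N$ and a power of $K_X$ is trivial on $\Omega$. If the lower limit in the theorem is not positive, then \eqref{hsc} gives a sequence with $\ve_i\sup_\Omega|Rm(\omega_i)|\to0$. By Proposition \ref{local}, $f$ is Seifert at $y$. In that case the reduced fiber is a smooth connected torus quotient, which also proves the corollary.

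If $f$ is Seifert everywhere, apply Lemma \ref{cover}. The induced map $Y'\to X_{can}$ is finite, and a power of $L$ is the pullback of an ample bundle under it. So $L$ is ample. Lemma \ref{ample} gives condition (3) of Theorem \ref{main}, and hence (1).
\end{proof}

\subsection{The collapsed limit}
For the rest of the proof $K_X$ is only nef, and we assume condition (2) of Theorem \ref{main}. By \eqref{hsc}, the curvature is bounded along a sequence of times. We move these times forward by a fixed small amount. The doubling time estimate and Shi's estimates (see \cite{Ha}) then give $t_i\to\infty$ with
$$|\nabla^lRm(\omega_i)|_{\omega_i}\le C_l\qquad\text{for all }l\ge0.$$
Let $\mu_i=\omega_i^n/\int_X\omega_i^n$. Two further bounds are known to hold along any long time solution:
\begin{equation}\label{diam}
\mu_i\le C\omega_0^n,\qquad \operatorname{diam}(X,\omega_i)\le C .
\end{equation}
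We recall the proof of the first (see also \cite{To}). Write $\omega=e^{-t}\omega_0-(1-e^{-t})Ric(\omega_0)+\ddb\varphi$, with $\dot\varphi+\varphi=\log(e^{mt}\omega^n/\omega_0^n)$. Jensen's inequality bounds $\int_X\varphi\,\omega_0^n$ above, so $\varphi\le C$ because $\ddb\varphi\ge-C\omega_0$. Also $\ddot\varphi+\dot\varphi=-R-\nu\le C$, so $\dot\varphi\le C$. The second bound follows from the first by \cite[Theorem 3.1]{GPSS}. That theorem bounds the diameter of a K\"ahler metric in terms of an upper bound for its class and for $\int_X|\log(\mu_i/\omega_0^n)|^p\,d\mu_i$ with some $p>n$.

The lower bound for the Green function under Ricci and diameter bounds \cite{BM} gives, for real smooth functions $u$,
\begin{equation}\label{green}
\sup_Xu\le\int_Xu\,d\mu_i+C\sup_X(-\Delta_{\omega_i}u).
\end{equation}

Fix a small $r_0>0$, much less than the conjugate radii, and let $\mathbb B_r\subset\C^n$ be the ball of radius $r$. A unitary frame at $x$ gives an exponential chart $\mathbb B_{r_0}\to X$, in which the pulled back metric and complex structure have uniform $C^l$ bounds. Let $B_i(x,r)$ denote the $\omega_i$-ball, and let $N_r(z)$ be the number of preimages of $z$ in $\mathbb B_r$. For $3r\le r_0$ and $z,z'\in B_i(x,r)$, lifting a short path from $z$ to $z'$ shows that $N_r(z)\le N_{3r}(z')$. Integrating in $z'$ gives
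\begin{equation}\label{mult}
N_r(z)\le Cr^{2n}/\operatorname{Vol}B_i(x,r).
\end{equation}
By volume comparison, $\mu_i(B_i(x,r))\ge c(r)$. So for fixed $r$, the $L^2$ norm of a lifted tensor on $\mathbb B_r$ is bounded by a constant times its $L^2(\mu_i)$ norm. Consequently, interior elliptic and interpolation estimates hold uniformly on $(X,\omega_i)$ when integrals are taken with respect to $\mu_i$.

Let $P_i\to X$ be the unitary frame bundle of $\omega_i$ with its natural metric. We use the following results of Fukaya \cite{Fu} and Cheeger--Fukaya--Gromov \cite[Section 2]{CFG}, valid after passing to a subsequence.

\begin{itemize}
\item[(C1)] There are a closed connected Riemannian manifold $Q$ with an isometric $U(n)$-action, and equivariant fiber bundle maps $\pi_i:P_i\to Q$. These maps are $o(1)$-Gromov-Hausdorff approximations and $o(1)$-almost Riemannian submersions, and their covariant derivatives of all orders are uniformly bounded.
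\item[(C2)] Any sequence of exponential charts subconverges smoothly to a K\"ahler ball $(\mathbb B,J,\omega)$, which we call a \emph{limit chart}. The lifts of $\pi_i$ converge smoothly to a Riemannian submersion $\pi$ from the unitary frame bundle of $\mathbb B$ to $Q$. There is a nilpotent Lie algebra $\mathfrak n$ of real holomorphic Killing fields on $\mathbb B$ whose natural lifts span $\ker d\pi$ at every frame. Near two frames with the same image in $Q$, two limit charts are identified by a local holomorphic isometry which respects $\pi$ and $\mathfrak n$.
\end{itemize}

Here $\mathfrak n$ is the Lie algebra of the limit of the local fundamental pseudogroups. The references work with orthonormal frames. The unitary version is obtained in the same way, since these pseudogroups preserve the complex structure and the equivariant fibration theorem holds for any compact group.

Put $B=Q/U(n)$, and let $\psi_i:X\to B$ be induced by $\pi_i$. We first need to show that $B$ is an orbifold. Loray, Pereira and Touzet \cite{LPT} proved that, on a compact K\"ahler manifold with pseudo-effective canonical bundle, a nonzero holomorphic polyvector field with values in a flat line bundle has no zeros. The next lemma adapts their argument to almost holomorphic fields.

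\begin{lem}\label{nozero}
Let $L_i$ be Hermitian holomorphic line bundles on $X$ with $c_1(L_i)=0$ in $H^2(X,\R)$, and let $v_i$ be smooth sections of $\Lambda^kT_X\otimes L_i$. Suppose that $v_i$ and the curvature of $L_i$ are bounded in every $C^l$ norm of $\omega_i$, that $\sup|\bar\partial v_i|\to0$, and that $\sup|v_i|\ge c$. Then $\liminf_{i\to\infty}\inf_X|v_i|>0$.
\end{lem}

\begin{proof}
The curvature of $L_i$ is $\ddb u_i$ for a function $u_i$ of mean zero. By \eqref{green} and elliptic estimates, $u_i$ is bounded in every $C^l$. So we may assume that the metric on $L_i$ is flat. We drop the index $i$ from tensors, and write $(\cdot,\cdot)$ and $\|\cdot\|$ for the product and norm of $L^2(\mu_i)$. Lowering indices turns $v$ into an $L_i$-valued $(0,k)$-form $\gamma$ with $\nabla^{0,1}\gamma\to0$ in every $C^l$. In particular $\bar\partial^*\bar\partial\gamma\to0$ uniformly.

Since $K_X$ is nef, there is a smooth function $\phi$ with
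$$Ric(\omega_i)-\ddb\phi\le\tfrac1i\,\omega_i,\qquad\int_Xe^\phi\,d\mu_i=1 .$$
Then $\Delta\phi\ge-C$, $\sup\phi\ge0$ and $\int\phi\,d\mu_i\le0$. By \eqref{green}, $\phi\le C$ and $\int|\phi|\,d\mu_i\le C$. We have $|\gamma|\ge c$ on a ball of fixed radius, so Jensen's inequality on that ball gives
\begin{equation}\label{lower}
(\gamma,e^\phi\gamma)\ge c .
\end{equation}
The Bochner--Kodaira formula with weight $e^\phi$ gives
$$\int_X|\bar\partial^*(e^\phi\gamma)|^2e^{-\phi}\,d\mu_i\le\int_X\Big(|\nabla^{0,1}\gamma|^2+\frac ki|\gamma|^2\Big)e^\phi\,d\mu_i\longrightarrow0 .$$
Hence $\|\bar\partial^*(e^\phi\gamma)\|\to0$.

Let $\Box$ be the $\bar\partial$-Laplacian and $\gamma_s=e^{-s\Box}\gamma$. The semigroup is a contraction and commutes with $\bar\partial$ and $\bar\partial^*$. So, uniformly in $s$,
$$\Big|\frac d{ds}(\gamma_s,e^\phi\gamma)\Big|\le\|\bar\partial^*\gamma\|\,\|\bar\partial^*(e^\phi\gamma)\|+\|\bar\partial^*\bar\partial\gamma\|\,\|e^\phi\gamma\|\longrightarrow0 .$$
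Choose $s_i\to\infty$ slowly and put $\eta=\gamma_{s_i}$. By \eqref{lower}, $|(\eta,e^\phi\gamma)|\ge c$ for large $i$. The spectral theorem gives $\|\Box^l\eta\|\le C_ls_i^{-l}$, so $\eta$ is bounded in every $C^l$. As $L_i$ is Hermitian flat, the K\"ahler identities give $\|\nabla^{1,0}\eta\|^2=\|\partial\eta\|^2=(\Box\eta,\eta)\to0$.

The function $w=\langle\gamma,\eta\rangle$ is bounded in every $C^l$, and
$$\bar\partial w=\langle\nabla^{0,1}\gamma,\eta\rangle+\langle\gamma,\nabla^{1,0}\eta\rangle$$
tends to zero in $L^2(\mu_i)$, hence in $C^1$. So $\Delta w\to0$ uniformly, and the oscillation of $w$ tends to zero by \eqref{green}. Its mean with respect to the probability measure $e^\phi\mu_i$ is bounded away from zero. Therefore $|w|\ge c$ on $X$, and so $|\gamma|\ge c$ on $X$.
\end{proof}

\begin{lem}\label{orbifold}
The action of $U(n)$ on $Q$ has finite stabilizers, and $b:=\dim B$ satisfies $b\ge2\nu$. Moreover there is $\delta>0$ such that, for large $i$, every subset of $X$ of $\omega_i$-diameter less than $\delta$ has a neighborhood on which the class $\alpha$ vanishes.
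\end{lem}

\begin{proof}
By (C2), the first assertion means that no nonzero $V\in\mathfrak n$ has a zero. In a limit chart put
$$\mathfrak k=\{V\in\mathfrak n:\ [V,V']=0\text{ and }\omega(V,V')\equiv0\text{ for all }V'\in\mathfrak n\}.$$
This subspace is preserved by changes of chart, so $k=\dim\mathfrak k$ does not depend on the chart.

Suppose that $V\in\mathfrak n$ vanishes at $x$. Its flow preserves the norm $|V'(x)|^2+|\nabla V'(x)|^2$ on $\mathfrak n$. So $\operatorname{ad}V$ is both skew-symmetric and nilpotent, and $V$ is central. Then $d(\omega(V,V'))=\iota_{[V',V]}\omega=0$, and $\omega(V,V')$ vanishes at $x$. Thus $V\in\mathfrak k$. It therefore suffices to assume $k\ge1$ and to show that, for a basis $V_1,\dots,V_k$ of $\mathfrak k$, the holomorphic $k$-vector field
$$\Xi=V_1^{1,0}\wedge\dots\wedge V_k^{1,0}$$
has no zero.

First, $\Xi\not\equiv0$. Take a point $x$ where the evaluation $\mathfrak k\to T_x\mathbb B$ has maximal rank, and let $V\in\mathfrak k$ vanish at $x$. We can extend $V$ to a smooth family $V_z\in\mathfrak k$ with $V_z(z)=0$ for $z$ near $x$. Differentiating in $z$ shows that the image of $\nabla V(x)$ lies in $\mathfrak k(x)$. Since $\mathfrak k$ is abelian, $\nabla V(x)$ also annihilates $\mathfrak k(x)$. Being skew-symmetric with square zero, it vanishes, and so $V=0$. Thus the vectors $V_j(x)$ are independent over $\R$. Their span is $\omega$-isotropic, so they are independent over $\C$, and $\Xi(x)\ne0$.

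Next we transfer $\Xi$ to $X$. Regard it as a $\Lambda^k\C^n$-valued function on the frame bundle of $\mathbb B$. It is invariant under $\mathfrak n$, so it descends locally to $Q$. A change of basis or of chart multiplies it by a nonzero real constant. We obtain a $U(n)$-equivariant flat real line bundle $\ell$ on $Q$, whose local parallel sections are $\mathfrak u(n)$-invariant, and an equivariant section $\Xi$ of $\Lambda^k\C^n\otimes\ell$. Fix an invariant metric on $\ell$. Pulling back by $\pi_i$ and dividing by $U(n)$ gives flat real line bundles $\ell_i$ on $X$, and smooth sections $v_i$ of $\Lambda^kT_X\otimes L_i$, where $L_i=\ell_i\otimes\C$.

By (C1), these data satisfy the $C^l$ bounds of Lemma \ref{nozero}. By (C2), $v_i$ converges smoothly to $\Xi$ in every limit chart, so $\sup|\bar\partial v_i|\to0$. Finally $\sup|v_i|=\max_Q|\Xi|>0$ and $\inf|v_i|=\min_Q|\Xi|$. Lemma \ref{nozero} shows that $\Xi$ has no zero.

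The action on $Q$ is thus locally free and admits a connection form. Its pullback by $\pi_i$ is a connection on $P_i$, whose curvature is the pullback of a horizontal form on $Q$. Horizontal forms of degree greater than $b$ vanish. Since $\alpha^\nu\ne0$, Chern--Weil theory gives $b\ge2\nu$.

Finally, let $S\subset Q$ be a slice with image $D\subset B$. Then $\pi_i^{-1}(S)\to\psi_i^{-1}(D)$ is a finite covering on which $T_X$ has a tautological frame. Hence $\alpha$ vanishes on $\psi_i^{-1}(D)$. Cover $B$ by finitely many such $D$, and take $2\delta$ to be a Lebesgue number of the cover.
\end{proof}

Let $\sigma$ be the push-forward to $B$ of the volume of $Q$. The fibers of $\pi_i$ have bounded second fundamental form, so their volumes are uniformly comparable with one another. Hence, for $y\in B$ and $r\le1$,
\begin{equation}\label{measure}
c\,\sigma\le(\psi_i)_*\mu_i\le C\sigma,\qquad\sigma(B(y,r))\ge c\,r^b .
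\end{equation}
Let $B^\circ\subset B$ be the principal stratum. It is a Riemannian manifold of full $\sigma$-measure, on which $\sigma$ has a smooth positive density.

\subsection{Construction of the fibration}
Call an irreducible compact analytic set $A\subset X$ of dimension $d\ge1$ \emph{null} if $\alpha\cdot[\omega_0]^{d-1}\cdot A=0$. Both $\alpha$ and $C[\omega_0]-\alpha$ are nef, so a null set satisfies $\alpha^j\cdot[\omega_0]^{d-j}\cdot A=0$ for all $j\ge1$. Thus
\begin{equation}\label{null}
\int_A\omega_i^d=\ve_i^d\int_A\omega_0^d .
\end{equation}

\begin{lem}\label{dimension}
We have $b=2\nu$. If $m\ge1$, then the $m$-dimensional null sets cover a subset of $X$ of positive measure.
\end{lem}

\begin{proof}
If $m=0$, this follows from $2\nu\le b\le2n$. Let $m\ge1$. We begin with the compactness argument of Ruan \cite{Ru}. On a holomorphic coordinate ball of radius $r$, let $e_i$ be the trace of $\omega_i$ with respect to the Euclidean metric. There is $\delta_0>0$, independent of $i$, such that
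\begin{equation}\label{eps}
r^{2-2n}\int_{|z|<r}e_i\le\delta_0\quad\Longrightarrow\quad e_i\le64r^{-2}\ \text{ for }|z|<r/4 .
\end{equation}
To see this, scale to $r=1$, and let $z_0$ maximize $(\frac12-|z|)^2e_i$ on $|z|\le\frac12$. If the maximum exceeds $4$, then $e_i\le4\varrho^{-2}$ on the ball of radius $\varrho=e_i(z_0)^{-1/2}$ about $z_0$. The Chern--Lu inequality $\Delta e_i\ge-Ce_i^2$, the mean value inequality and Lelong's monotonicity formula then give $1\le C\varrho^{2-2n}\int_{|z-z_0|<\varrho}e_i\le C\delta_0$. This is false for small $\delta_0$.

We may assume that $\omega_i$ converges weakly to a closed positive current. By Siu's theorem \cite{Si}, the points where its Lelong number is at least a fixed small constant form a proper analytic subset $Z$. By \eqref{eps}, $\omega_i\le C_K\omega_0$ on each compact set $K\subset X\setminus Z$.

Near a point of $X\setminus Z$, the identity map therefore lifts to holomorphic maps into the exponential charts at that point, with bounded derivatives. They subconverge smoothly to a holomorphic map $\Phi$ into a limit chart. After a diagonal argument, $\omega_i\to T$ smoothly and $\psi_i\to\psi$ uniformly on compact subsets of $X\setminus Z$. Locally $T=\Phi^*\omega$, and $\psi$ is the composition of $\Phi$ with the projection $\mathbb B\to B$. In particular $\psi$ is smooth over $B^\circ$, and there
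\begin{equation}\label{lip}
|d\psi(\xi)|\le|\xi|_T\qquad\text{for all tangent vectors }\xi .
\end{equation}
Since $[\omega_i]^{\nu+1}\cdot[\omega_0]^{m-1}\to0$, the semipositive form $T$ has complex rank at most $\nu$ everywhere.

By \eqref{diam} there is a compact set $K\subset X\setminus Z$ with $\mu_i(K)\ge\frac12$ for all $i$. Then \eqref{measure} gives $\sigma(\psi(K))>0$. By Sard's theorem, the open set $X^\circ\subset\psi^{-1}(B^\circ)$ on which $\psi$ is a submersion is nonempty. Now \eqref{lip} gives $b\le2\nu$, so $b=2\nu$. It also shows that $\ker d\psi=\ker T$ on $X^\circ$.

For almost every $y\in B^\circ$, the fiber $\psi^{-1}(y)$ lies in $X^\circ$. It is then either empty or a closed complex submanifold of $X\setminus Z$ of dimension $m$. By \eqref{lip}, the pullback of the volume form of $B^\circ$ is, on $X^\circ$, a bounded multiple of $T^\nu$. Integration along the fibers and Fatou's lemma give, for every K\"ahler form $\theta$ on $X$,
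$$\int_{B^\circ}\Big(\int_{\psi^{-1}(y)}\theta\wedge\omega_0^{m-1}\Big)dy\le C\int_{X^\circ}T^\nu\wedge\theta\wedge\omega_0^{m-1}\le C\,\alpha^\nu\cdot[\theta]\cdot[\omega_0]^{m-1},$$
with $C$ independent of $\theta$.

Take $\theta=\omega_0$. Almost every fiber has finite volume, so its closure is analytic in $X$ by Bishop's theorem \cite{Bi}. Now take $\theta=\omega_j$ and let $j\to\infty$. The right side tends to zero, so for almost every $y$ all components of this closure are null. These fibers contain almost every point of $X^\circ$.
\end{proof}

\begin{lem}\label{fibration}
Every irreducible analytic set $A\subset X$ of dimension $d\ge1$ satisfies
\begin{equation}\label{vol}
\int_A\omega_i^d\ge c\,\ve_i^m\qquad\text{for large }i.
\end{equation}
Moreover, there is a surjective holomorphic map $h:X\to Y$ with connected fibers onto a normal space of dimension $\nu$, such that $\alpha$ vanishes on a neighborhood of each fiber.
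\end{lem}

\begin{proof}
Let $x\in A$ and $3r\le r_0$. By the monotonicity formula, the preimage of $A$ in the exponential ball $\mathbb B_r$ at $x$ has volume at least $c\,r^{2d}$. By \eqref{measure} and Lemma \ref{dimension}, $\mu_i(B_i(x,r))\ge c\,r^{2\nu}$ for $i\ge i(r)$. Combining these with \eqref{mult} and \eqref{class}, we get
\begin{equation}\label{density}
\int_{A\cap B_i(x,r)}\omega_i^d\ge c\,r^{2d-2n}\operatorname{Vol}B_i(x,r)\ge c\,r^{2d-2m}\ve_i^m\qquad\text{for }i\ge i(r).
\end{equation}
Here $c$ is independent of $r$, and neither $c$ nor $i(r)$ depends on $A$ or $x$. This proves \eqref{vol}. Comparing with \eqref{null}, we see that null sets have dimension at most $m$.

If $m=0$, take $h$ to be the identity. Let $m\ge1$. The Barlet space of $m$-cycles of $X$ has countably many irreducible components, and they are compact because $X$ is K\"ahler \cite{Fj,Li}. By Lemma \ref{dimension}, one of them, $\mathcal C$, contains a null set with multiplicity one and has members covering $X$. Its general member is reduced and irreducible, so all members are connected. All members are homologous, so they have the same $\omega_0$-volume, and their components are null because $\alpha$ is nef.

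By \eqref{null}, and \eqref{density} with $d=m$, a member contains the centers of at most $C$ disjoint $\omega_i$-balls of radius $r$ when $i\ge i(r)$. Here $C$ is independent of $r$. As the member is connected, its diameter is at most $4Cr$. Hence the $\omega_i$-diameters of the members tend to zero uniformly.

Fix a member, and let $E$ be the union of all members which meet it. This is a compact analytic set whose $\omega_i$-diameter tends to zero. By Lemma \ref{orbifold}, $\alpha$ vanishes near $E$. So the components of $E$ are null, and $\dim E=m$. Only finitely many $m$-cycles of a given volume are supported in $E$. Thus \emph{each member meets only finitely many others}.

Let $\mathcal U\subset\mathcal C\times X$ be the incidence variety, which is irreducible. The projection $\mathcal U\to X$ is surjective and, by the last paragraph, finite. A reduced irreducible member is not contained in any other member, since the volumes are equal. So its general point lies on no other member, and $\mathcal U\to X$ has degree one. Since $X$ is normal, $\mathcal U\cong X$. We obtain a holomorphic map $X\to\mathcal C$ whose fibers are the supports of the members, and we let $h$ be its Stein factorization. The last assertion follows from Lemma \ref{orbifold}.
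\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
The implication (1)$\Rightarrow$(2) is trivial. The implication (3)$\Rightarrow$(1), and the semi-ampleness of $K_X$ under (3), were proved above.

Assume (2), and let $h$ be given by Lemma \ref{fibration}. Proposition \ref{local} applies near each fiber, so $h$ is Seifert everywhere. Let $h':X'\to Y'$ be given by Lemma \ref{cover}. We keep the notation $\omega_i$ for the pulled back metrics. Integration along the fibers gives K\"ahler forms $\ve_i^{-m}h'_*(\omega_i^{m+1})$ on $Y'$. Write $K_{X'}=h'^*L$ as in Lemma \ref{ample}. By \eqref{class}, the classes of these forms converge to a positive multiple of $c_1(L)$. So $L$ is nef.

Let $D\subset Y'$ be an irreducible analytic set of dimension $d\ge1$, and let $F$ be a fiber of $h'$. Applying \eqref{vol} to the image of $h'^{-1}(D)$ in $X$ gives
$$c\,\ve_i^m\le\int_{h'^{-1}(D)}\omega_i^{m+d}=\binom{m+d}{d}(2\pi)^d\,(L^d\cdot D)\Big(\int_F\omega_0^m\Big)\ve_i^m+O(\ve_i^{m+1}).$$
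Hence $L^d\cdot D>0$. On a compact K\"ahler manifold, a nef class with positive top intersection on every irreducible analytic set is K\"ahler \cite{DP}. So $L$ is ample, and $K_{Y'}$ is ample by Lemma \ref{ample}. This is (3).
\end{proof}

\begin{rem}
(i) The rate in Theorem \ref{rate} cannot be improved. Let $X$ be the product of a K3 surface with a Ricci-flat metric $\omega_S$ and a curve with a metric $\omega_C$ satisfying $Ric(\omega_C)=-\omega_C$. Then $e^{-t}\omega_S+\omega_C$ solves \eqref{nkrf}, and its maximal curvature is comparable to $e^t$.

(ii) The results of \cite{Z1,WZ} were not used, so Theorem \ref{main} gives another proof that the singularity type is independent of the initial metric. It also shows that the maximal curvature of a type IIb solution tends to infinity as $t\to\infty$, and not only along a sequence of times.

(iii) Unlike Theorem \ref{main}, Theorem \ref{rate} assumes semi-ampleness. Without abundance, our method gives no rate of blowup. We also do not prove that the curvature stays bounded near a Seifert fiber when other fibers of $f$ fail to be Seifert.
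\end{rem}

\begin{thebibliography}{99}
\bibitem{BM} Bando, S. and Mabuchi, T., Uniqueness of Einstein K\"ahler metrics modulo connected group actions, Adv. Stud. Pure Math. 10 (1987), 11-40
\bibitem{Bi} Bishop, E., Conditions for the analyticity of certain sets, Michigan Math. J. 11 (1964), 289-304
\bibitem{C} Cao, H.-D., Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds, Invent. Math. 81 (1985), 359-372
\bibitem{CFG} Cheeger, J., Fukaya, K. and Gromov, M., Nilpotent structures and invariant metrics on collapsed manifolds, J. Amer. Math. Soc. 5 (1992), 327-372
\bibitem{DP} Demailly, J.-P. and P\u aun, M., Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004), 1247-1274
\bibitem{DPS} Demailly, J.-P., Peternell, T. and Schneider, M., Compact complex manifolds with numerically effective tangent bundles, J. Algebraic Geom. 3 (1994), 295-345
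\bibitem{FZy} Fong, F.T.-H. and Zhang, Y.S., Local curvature estimates of long-time solutions to the K\"ahler-Ricci flow, arXiv:1903.05939
\bibitem{FZ} Fong, F.T.-H. and Zhang, Z., The collapsing rate of the K\"ahler-Ricci flow with regular infinite time singularity, J. Reine Angew. Math. 703 (2015), 95-113
\bibitem{Fj} Fujiki, A., Closedness of the Douady spaces of compact K\"ahler spaces, Publ. Res. Inst. Math. Sci. 14 (1978), 1-52
\bibitem{Fu} Fukaya, K., A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters, J. Differential Geom. 28 (1988), 1-21
\bibitem{GPSS} Guo, B., Phong, D.H., Song, J. and Sturm, J., Diameter estimates in K\"ahler geometry II: removing the small degeneracy assumption, arXiv:2405.18280
\bibitem{Ha} Hamilton, R.S., The formation of singularities in the Ricci flow, Surveys in differential geometry, Vol. II, 7-136, Int. Press, 1995
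\bibitem{HT} Hein, H.-J. and Tosatti, V., Remarks on the collapsing of torus fibered Calabi-Yau manifolds, Bull. Lond. Math. Soc. 47 (2015), 1021-1027
\bibitem{Ho} H\"oring, A., Manifolds with nef cotangent bundle, Asian J. Math. 17 (2013), 561-568
\bibitem{HL} Hu, Z. and Liu, K., Good minimal models and termination with scaling for compact K\"ahler pairs, arXiv:2611.41013
\bibitem{IM} Iwai, M. and Matsumura, S., Abundance theorem for minimal compact K\"ahler manifolds with vanishing second Chern class, arXiv:2205.10613
\bibitem{Ko} Koll\'ar, J., Shafarevich maps and plurigenera of algebraic varieties, Invent. Math. 113 (1993), 177-215
\bibitem{Li} Lieberman, D., Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds, Lecture Notes in Math. 670, 140-186, Springer, 1978
\bibitem{LPT} Loray, F., Pereira, J.V. and Touzet, F., Singular foliations with trivial canonical class, Invent. Math. 213 (2018), 1327-1380
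\bibitem{OA} OpenAI, Log abundance in characteristic zero, preprint (2026), github.com/openai/math
\bibitem{Ro} Royden, H.L., The Ahlfors-Schwarz lemma in several complex variables, Comment. Math. Helv. 55 (1980), 547-558
\bibitem{Ru} Ruan, W.-D., On the convergence and collapsing of K\"ahler metrics, J. Differential Geom. 52 (1999), 1-40
\bibitem{Si} Siu, Y.-T., Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, Invent. Math. 27 (1974), 53-156
\bibitem{TZo} Tian, G. and Zhang, Z., On the K\"ahler-Ricci flow on projective manifolds of general type, Chinese Ann. Math. Ser. B 27 (2006), 179-192
\bibitem{To} Tosatti, V., Immortal solutions of the K\"ahler-Ricci flow, arXiv:2405.04444
\bibitem{ToZ} Tosatti, V. and Zhang, Y.G., Infinite-time singularities of the K\"ahler-Ricci flow, Geom. Topol. 19 (2015), 2925-2948
\bibitem{WZ} Wondo, H. and Zhang, Z., Independence of singularity type for numerically effective K\"ahler-Ricci flows, arXiv:2308.12527
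\bibitem{WY} Wu, D. and Yau, S.-T., Negative holomorphic curvature and positive canonical bundle, Invent. Math. 204 (2016), 595-604
\bibitem{Y} Yau, S.-T., On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978), 339-411
\bibitem{Z1} Zhang, Y.S., Infinite-time singularity type of the K\"ahler-Ricci flow, J. Geom. Anal., https://doi.org/10.1007/s12220-017-9949-2
\bibitem{Z2} Zhang, Y.S., Infinite-time singularity type of the K\"ahler-Ricci flow II, arXiv:1809.01305
\bibitem{Z3} Zhang, Y.S., Compact K\"ahler manifolds with a type-III solution to the K\"ahler-Ricci flow, arXiv:2611.40611
\end{thebibliography}
\end{document}
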